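\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\PP{\mathbb P}
\def\AA{\mathbb A}
\def\GG{\mathbb G}
\def\O{\mathcal O}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}

\title[Hypersurfaces of bidegree $(2,2)$]{Stable irrationality of hypersurfaces\\ of bidegree $(2,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a very general hypersurface of bidegree $(2,2)$ in
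$\PP^m\times\PP^n$ is not retract rational, hence not stably rational, for
$m\le n\le\binom{m+1}{2}-O(m^{4/5})$. As it is rational for
$n\ge\binom{m+2}{2}$, the transition takes place at $n=m^2/2+O(m)$.
The proof combines a degeneration to an anisotropic quadric bundle with a
Noether--Lefschetz theorem for double covers of Grassmannians.
\end{abstract}
\maketitle

\section{Introduction}
A complex variety $X$ is \emph{retract rational} if the identity of some dense
open subset of $X$ factors through an open subset of an affine space. Rational
and stably rational varieties have this property. In this paper we study it for
hypersurfaces $X\subset\PP^m_\CC\times\PP^n_\CC$ of bidegree $(2,2)$, where
$1\le m\le n$.

Write the equation of $X$ as $\sum_{i\le j}x_ix_jQ_{ij}(y)=0$. For
$n\ge\binom{m+2}{2}$ the quadrics $Q_{ij}$ have a common zero. This gives a
section of the quadric bundle $X\to\PP^m$, so a smooth $X$ is rational. Our main
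result says that very general members are irrational almost up to this bound.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that a very general hypersurface of bidegree $(2,2)$
in $\PP^m_\CC\times\PP^n_\CC$ is not retract rational whenever
$$
m\le n\le\binom{m+1}{2}-Cm^{4/5}.
$$
In particular, for large $m$ it is not stably rational if $m\le n\le m^2/2$.
\end{theorem}

The conclusion holds for every equation whose coefficients are algebraically
independent over $\QQ$. For a given $m$, about $m$ values of $n$ just below
$\binom{m+2}{2}$ remain undecided. The constant $C$ is large, so small cases such
as $\PP^3\times\PP^3$ are not covered. Our obstruction is $R$-equivalence, and we
do not decide whether these hypersurfaces admit a decomposition of the diagonal.

For $m=2$ the answer is known. Very general members are stably irrational for
$n=2$ by Hassett--Tschinkel \cite{HT} and for $n=3$ by
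Hassett--Pirutka--Tschinkel \cite{HPT}, and they are rational for $n\ge4$ by the
Tsen--Lang theorem. Building on Colliot-Th\'el\`ene--Ojanguren \cite{CTO},
Schreieder \cite{Sch} treated quadric bundles over $\PP^m$ whose coefficients have
large degree compared with $m$. See \cite{NO,FL} for other bidegrees. Bounds on the
degree that do not depend on the dimension were recently obtained for hypersurfaces
in projective space, by Hotchkiss \cite{Hot} in degree at least five and by
B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} in degree four. Liang--Xu
\cite[Corollaries 1.5 and 1.7]{LX} then decided stable rationality for very general
ample hypersurfaces in $(\PP^N)^r$ with $r\ge2$, except for bidegree $(2,2)$.
Theorem~\ref{thm:main} supplies this case for large $N$.

\begin{corollary}
Let $d,e\ge1$ and let $N$ be larger than an absolute constant. A very general
hypersurface of bidegree $(d,e)$ in $\PP^N_\CC\times\PP^N_\CC$ is stably rational
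if and only if $d=1$ or $e=1$.
\end{corollary}

We degenerate an open subset of $X$ to a bundle of affine quadrics $\sigma=1$ over
a variety $Z$ which is not uniruled, with $\sigma$ anisotropic over $\CC(Z)$.
The subvariety $Z\subset\PP^m\times\PP^n$ is cut out step by step. A typical step
uses a product of two binomials which becomes $au^2$ modulo the earlier equations.
It imposes $u=0$ and adds the entry $a$ to $\sigma$. This way of producing a diagonal
form in the normal directions comes from \cite[Section~4]{BBPZ}. That an anisotropic
quadric can separate one part of a special fiber from the rest is an idea from the
work of Chatzistamatiou--Levine \cite{CL} on generic hypersurfaces.

There are two difficulties in bidegree $(2,2)$. First, the process has to be started
twice, once to identify variables of the two factors and once to create a nonlinear
relation. The obvious first step has $a=1$ in both cases, and $\langle1,1\rangle$ is
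isotropic. We make the second start with a quadratic line complex, and prove
anisotropy by Hodge theory. Second, we must use nearly all the square classes
$x_ix_j$. So the monomials of high degree that make $Z$ non-uniruled have to be built
almost entirely from variables of the second factor.

Section~\ref{sec:criterion} gives the irrationality criterion and
Section~\ref{sec:grass} contains the Hodge theory. We construct $Z$ in
Section~\ref{sec:construction} and prove Theorem~\ref{thm:main} in
Section~\ref{sec:proof}.

\section{Preliminaries}
All fields contain $\CC$. Two $F$-points of a proper scheme $Y$ over a field $F$ are
\emph{directly linked} if both lie in $g(\PP^1(F))$ for some $F$-morphism
$g\colon\PP^1_F\to Y$. This relation generates \emph{$R$-equivalence}. If $Y$ is
smooth, projective and retract rational over $F$, then any two $F$-points are
$R$-equivalent \cite[Theorems 2.3.6 and 2.4.3]{AM}. The next lemma is well known
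(see \cite{Kol}).

\begin{lemma}\label{lem:spec}
Let $\mathcal Y$ be a proper scheme over $\kappa[[\pi]]$. Then $R$-equivalent
$\kappa((\pi))$-points of the generic fiber specialize to $R$-equivalent
$\kappa$-points of the special fiber.
\end{lemma}
\begin{proof}
A morphism from $\PP^1_{\kappa((\pi))}$ to the generic fiber extends to a surface $S$
obtained from $\PP^1_{\kappa[[\pi]]}$ by finitely many blow-ups of closed points of the
special fiber \cite[Theorem 26.1]{Lip}. All $\kappa$-points of the special fiber of $S$
are $R$-equivalent, by induction on the number of blow-ups. Indeed, nonconstant maps
from $\PP^1_\kappa$ lift to a blow-up, and an exceptional curve either is $\PP^1_\kappa$
or has no $\kappa$-point.
\end{proof}

We denote the form $\sum a_iv_i^2$ by $\langle a_1,\dots,a_r\rangle$. We need the easy
half of Springer's theorem.

\begin{lemma}\label{lem:springer}
Let $\Lambda$ be a valued field with value group $\Gamma$. Let $q_1,\dots,q_s$ be
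quadratic forms over the valuation ring with anisotropic reductions, and let
$a_1,\dots,a_s\in\Lambda^\times$ have distinct values in $\Gamma/2\Gamma$. Then
$a_1q_1\perp\dots\perp a_sq_s$ is anisotropic.
\end{lemma}
\begin{proof}
On a nonzero vector, $q_i$ takes a nonzero value with valuation in $2\Gamma$. So the
nonzero summands have distinct valuations.
\end{proof}

In particular, a diagonal form whose entries are distinct squarefree monomials is
anisotropic over the rational function field in the variables.

\begin{lemma}\label{lem:cy}
For $r\ge2$ and $c\in\CC^\times$, the hypersurface
$c+t_1\cdots t_r(t_1+\dots+t_r)=0$ in the torus $\GG_m^r$ is smooth, irreducible and
not uniruled.
\end{lemma}
\begin{proof}
The exponents of the polynomial are the vertices of an $r$-dimensional simplex, so the
polynomial is nondegenerate with respect to its Newton polytope. The point $(1,\dots,1)$
is the barycenter of this simplex. By \cite{Kho}, the hypersurface is smooth and
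irreducible, and its geometric genus is the number of interior lattice points, which is
positive.
\end{proof}

\section{A criterion for irrationality}\label{sec:criterion}
We work on the chart $\AA^m\times\AA^n$ where $x_0=y_0=1$. A polynomial is called
\emph{biquadratic} if it has degree at most $2$ in the $x_i$ and degree at most $2$ in
the $y_i$.

Let $Z$ be a locally closed subvariety of this chart, and let $\O$ be the local ring of
the chart at the generic point of $Z$. A \emph{presentation} of $Z$ consists of a regular
system of parameters of $\O$, divided into blocks $u^{(1)},\dots,u^{(r)}$, together with
biquadratic polynomials $F_j$ and quadratic forms $\sigma_j$ over $\O$ such that
\begin{equation}\label{eq:presentation}
F_j\equiv\sigma_j(u^{(j)})\pmod{u^{(1)},\dots,u^{(j-1)}}\qquad(1\le j\le r).
\end{equation}
The \emph{form} of the presentation is the reduction $\sigma$ of
$\sigma_1\perp\dots\perp\sigma_r$ to $\CC(Z)$.

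\begin{proposition}\label{prop:criterion}
Suppose that $Z$ has positive dimension, is not uniruled, and has a presentation whose
form is anisotropic and represents $1$. Then a very general hypersurface of bidegree
$(2,2)$ in $\PP^m\times\PP^n$ is not retract rational.
\end{proposition}
\begin{proof}
Choose an affine neighbourhood $\Omega$ of the generic point of $Z$ on which the data
are regular, the congruences \eqref{eq:presentation} hold, and the parameters cut out $Z$
transversally. Replace $Z$ by $Z\cap\Omega$. Let $G$ be a biquadratic polynomial whose
coefficients are algebraically independent over the field generated over $\QQ$ by those
of the $F_j$. Put $\omega_j=3^{r-j}$ and
$$
F=\sum_{j=1}^r\tau^{-2\omega_j}F_j-1+\tau G.
$$
The coefficients of $F$ are algebraically independent over $\QQ$, so $F$ defines a smooth
hypersurface $X\subset\PP^m\times\PP^n$ over $\CC(\tau)$. Any complex equation with
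algebraically independent coefficients is the image of $F$ under an isomorphism of fields
$\overline{\CC(\tau)}\simeq\CC$. It therefore suffices to show that $X$ is not
geometrically retract rational.

Suppose that it is. Then $X$ is retract rational and has a point $P'$ over $\CC((\pi))$,
for a suitable root $\pi$ of $\tau$. Put $\kappa=\CC(Z)$ and $L=\kappa((\pi))$. All points
of $X(L)$ are then $R$-equivalent.

Introduce one new variable for each parameter, and let $\mathcal M$ be the subscheme of
$\Omega\times\Spec\CC[\tau,v]$ defined by $u^{(j)}=\tau^{\omega_j}v^{(j)}$ for all $j$.
It is smooth over the $\tau$-line. For $\tau\neq0$ its fiber is $\Omega$, and for $\tau=0$
it is $Z\times\Spec\CC[v]$. As $\omega_i>2\omega_j$ for $i<j$, the congruences
\eqref{eq:presentation} show that $F$ is regular on $\mathcal M$ and equals $\sigma(v)-1$
on the special fiber. Let $\mathcal U$ be the base change of $\{F=0\}\subset\mathcal M$ to
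$\kappa[[\pi]]$. Its generic fiber is open in $X_L$. Its special fiber is
$$
U_0=\{\sigma(v)=1\}\subset Z_\kappa\times\Spec\kappa[v],
$$
and $\mathcal U$ is smooth along $U_0$ by Euler's formula. Gluing $\mathcal U$ and $X_L$
gives a separated scheme. By Nagata's theorem it is a dense open subscheme of a proper
$\kappa[[\pi]]$-scheme $\mathcal X$, with generic fiber $X_L$. Write $\mathcal X_0$ for the
special fiber.

Let $\eta\in Z(\kappa)$ be the generic point, and let $Q$ be the fiber of $U_0\to Z_\kappa$
over $\eta$. We claim that $Q(\kappa)$ is a union of $R$-equivalence classes of
$\mathcal X_0(\kappa)$. Let $g\colon\PP^1_\kappa\to\mathcal X_0$ send some $\kappa$-point
into $Q$. Since $U_0$ is open in $\mathcal X_0$, we obtain a rational map
$\PP^1_\kappa\dashrightarrow Z_\kappa$ through $\eta$. It is constant, because $Z$ is not
uniruled. Thus $g$ is given by a vector $v$ of rational functions on $\PP^1_\kappa$ with
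$\sigma(v)=1$. If $v$ had a pole at a $\kappa$-point, its leading coefficient there would be
an isotropic vector of $\sigma$. So $g$ sends all $\kappa$-points into $Q$, which proves the
claim.

Since $\sigma$ represents $1$, Hensel's lemma gives a point $P\in X(L)$ specializing into
$Q(\kappa)$. By Lemma~\ref{lem:spec} and the claim, $P'$ also specializes into $Q(\kappa)$.
But the coordinates of $P'$ then lie in $\CC[[\pi]]$, so its specialization lies over a closed
point of $Z$. This contradicts $\dim Z>0$.
\end{proof}

\section{Double covers of Grassmannians}\label{sec:grass}
Let $G=\Gr(2,d+2)$ with $d\ge3$, so that $\dim G=2d$. A general quadratic form $R$ in the
Pl\"ucker coordinates defines a smooth double cover $p\colon V\to G$ with equation $w^2+R=0$.
Let $\iota$ be its involution. For $d=3$, the variety $V$ is a Gushel--Mukai sixfold and the
following lemma is known \cite{DK}. We also need the case $d=4$.

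\begin{lemma}\label{lem:NL}
The map $p_*\colon H_{2d}(V,\ZZ)\to H_{2d}(G,\ZZ)$ is surjective. If $R$ is very general, then
$\iota$ fixes every Hodge class in $H^{2d}(V,\QQ)$.
\end{lemma}
\begin{proof}
The projective cone $\overline E$ over $G$ is the union of the total space $E$ of $\O_G(1)$ and
the vertex $o$. The variety $V\subset E$ is a quadric section of $\overline E$, so
$\overline E\setminus V$ is affine of dimension $2d+1$. By Lefschetz duality,
$$
H_i(E,V;\ZZ)\simeq H^{4d+2-i}(\overline E\setminus V,\{o\};\ZZ)=0\qquad(i\le2d).
$$
This gives the first statement. It also shows that $\iota$ acts trivially on $H^i(V,\QQ)$ for
$i\ne2d$. Hence the anti-invariant part $H^-=\ker p_*$ of $H^{2d}(V,\QQ)$ is primitive.

We first show that the intersection form on $H^-$ is indefinite. On the chart of $2\times d$
matrices, the Pl\"ucker coordinates are $1$, the entries, and the $2\times2$ minors. Let $\Pi$ be
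the space of matrices
$$
\begin{pmatrix}a_0&a_1&a_2&0&\cdots&0\\ a_1&a_2&a_3&0&\cdots&0\end{pmatrix}.
$$
The minors generate the ideal of a twisted cubic in $\PP(\Pi)$, and a twisted cubic lies on a
smooth cubic surface. So there is a linear combination $c$ of products of an entry and a minor
such that $c|_\Pi$ is a nonsingular cubic form. Let $q$ be a quadratic form in the entries with
radical $\Pi$. Then $R_0=q+c$ is a section of $\O_G(2)$. At the origin, $w^2+R_0$ is
semi-quasihomogeneous, and its principal part is the sum of $c|_\Pi$ and $2d-3$ squares. By
Steenbrink's formula \cite{Ste}, its Milnor lattice has signature $(14,2)$ up to sign. The Milnor
fiber embeds in a nearby smooth $V$, and its cycles lie in $\ker p_*$ because they lie over the
chart. So $H^-$ is indefinite. By the Hodge--Riemann relations, $H^-$ is not spanned by Hodge
classes.

We conclude by the usual monodromy argument (see \cite[Chapter 3]{Voi}). The discriminant in
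$H^0(G,\O_G(2))$ is an irreducible hypersurface whose general point defines a divisor with one
node. The monodromy group is therefore generated by reflections in vanishing cycles, and these
cycles are conjugate up to sign. The loop $e^{i\vartheta}R$ acts as $\iota$. For $z\in H^-$, the
class $2z=z-\iota z$ is thus a combination of vanishing cycles.

For very general $R$, the space $A$ of Hodge classes in $H^-$ is stable under monodromy. A nonzero
element of $A$ is not fixed by $\iota$, so it is moved by one of the reflections. Then $A$ contains
one vanishing cycle, hence all of them, and $A=H^-$. We have excluded this, so $A=0$.
\end{proof}

\begin{proposition}\label{prop:seed}
Let $R$ be a very general quadratic form on $\bigwedge^2\CC^6$. Put $K_0=\CC(\xi_1,\dots,\xi_4)$
and $\bar\xi=(1,\xi_1,\dots,\xi_4,0)$. Then the form
$$
\psi(w,u_1,\dots,u_5)=w^2+R\bigl(\bar\xi\wedge(0,u_1,\dots,u_5)\bigr)
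$$
is anisotropic over $K_0$.
\end{proposition}
\begin{proof}
Let $H\subset\PP^5$ be the hyperplane with generic point $\bar\xi$. Let $G=\Gr(2,6)$ be the variety
of lines in $\PP^5$, and $G'=\Gr(2,5)$ the variety of lines in $H$. Then
$$
\widetilde G=\{(z,\ell)\in H\times G: z\in\ell\}
$$
is the blow-up of $G$ along $G'$, which has codimension $2$. It is also a $\PP^4$-bundle over $H$.

Let $V$, $V'$ and $\widetilde V$ be the double covers of $G$, $G'$ and $\widetilde G$ defined by
$R$. Then $\widetilde V$ is the blow-up of $V$ along $V'$. The decompositions
$$
H_8(\widetilde V,\ZZ)=H_8(V,\ZZ)\oplus H_6(V',\ZZ),\qquad
H_8(\widetilde G,\ZZ)=H_8(G,\ZZ)\oplus H_6(G',\ZZ)
$$
are compatible with the involutions, the Hodge structures and push-forward. Apply
Lemma~\ref{lem:NL} to $V$ and $V'$. We find that $p\colon\widetilde V\to\widetilde G$ is surjective
on $H_8(-,\ZZ)$, and that $\iota$ fixes all algebraic classes in $H_8(\widetilde V,\QQ)$.

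Choose an integral class $\gamma$ such that $p_*\gamma$ is the class of a fiber of
$\widetilde G\to H$. A fiber of $\widetilde V\to H$ then has class $\gamma+\iota\gamma$. For any
fourfold $S\subset\widetilde V$, the degree of $S\to H$ is
$$
S\cdot(\gamma+\iota\gamma)=2\,S\cdot\gamma,
$$
which is even. So $\widetilde V\to H$ has no rational section. Its generic fiber is the quadric
$\psi=0$.
\end{proof}

\section{The construction}\label{sec:construction}
Let $k$ be a large integer, and put
$$
e=\lfloor k^{1/5}\rfloor,\qquad N=3e+1,\qquad h=k-5-\binom N2 .
$$
Let $T$ be the torus with coordinates $t_1,\dots,t_h$. We set $t_i=1$ for $i>h$, and write
$t_{[i,j]}=t_it_{i+1}\cdots t_j$, where an empty product is $1$. The last seven coordinates are
also called $\xi_1,\dots,\xi_5,\theta,\zeta$. The variables $t_i$ with $N<i\le h-7$ are called
\emph{ordinary}.

\subsection*{The variety $Z$}
Divide $\{1,\dots,h\}$ into consecutive intervals $I_0,I_1,\dots,I_b$, with $I_0=\{1,\dots,3e\}$
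and $e/3\le|I_\alpha|\le e-1$ for $\alpha\ge1$. As $k$ is large, we have $b\ge2$ and
$|I_\alpha|\ge13$, and $b=O(k^{4/5})$. Put
\begin{equation}\label{eq:f}
f_\alpha=c_\alpha+\nu_\alpha\ell_\alpha,\qquad
\nu_\alpha=\prod_{i\in I_\alpha}t_i,\qquad \ell_\alpha=\sum_{i\in I_\alpha}t_i,
\end{equation}
where $c_0=\zeta$ and $c_\alpha=1$ for $\alpha\ge1$. Let $Z=\{f_0=\dots=f_b=0\}\subset T$.

The last $b$ equations define a product of hypersurfaces as in Lemma~\ref{lem:cy}. The scheme $Z$
is smooth over this product, and its fibers are again such hypersurfaces. Hence $Z$ is smooth,
irreducible of dimension $h-b-1$, and not uniruled.

\subsection*{The embedding}
Let $\lambda_0,\dots,\lambda_k$ be the monomials
\begin{equation}\label{eq:list}
1,\qquad t_i\ \ (1\le i\le h),\qquad t_1\xi_j\ \ (1\le j\le5),\qquad
t_{[i,j]}\ \ (1\le i<j\le N),
\end{equation}
numbered so that $\lambda_0=1$, $\lambda_1=\theta$ and $\lambda_k=\zeta$. They are squarefree and
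distinct. Let $h'=\max I_{b-1}$ and define
$$
\mu_{i,d}=t_{[2d+1,2e]}\,t_{[i+1,i+d]}\qquad(2e\le i\le h',\ 0\le d\le e).
$$
For $i=2e$ or $d=0$, this monomial is in the list \eqref{eq:list}. For $i>2e$ and $d>0$ we have
\begin{equation}\label{eq:grid}
t_{[2d-1,2d]}\,\mu_{i,d}=t_{i+d}\,\mu_{i,d-1},\qquad t_i\,\mu_{i,d}=t_{i+d}\,\mu_{i-1,d}.
\end{equation}
Put $n_0=k+e(h'-2e)$, so that $n_0\le2k^{6/5}$. We embed $T$, and hence $Z$, in
$\AA^k\times\AA^{n_0}$ by
$$
x_i=y_i=\lambda_i\quad(1\le i\le k),\qquad y_{i,d}=\mu_{i,d}\quad(2e<i\le h',\ 1\le d\le e).
$$
Each $t_i$ is one of the coordinates $x_j$. In this way we regard polynomials in the $t_i$ as
functions on $\AA^k\times\AA^{n_0}$.

Fix $R$ as in Proposition~\ref{prop:seed}. Put $\xi=(1,\xi_1,\dots,\xi_5)$, and let $R_\xi$ be the
form $R(\xi\wedge(0,u_1,\dots,u_5))$ in the variables $u_1,\dots,u_5$.

\begin{proposition}\label{prop:presentation}
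The variety $Z\subset\AA^k\times\AA^{n_0}$ has a presentation whose form is isometric to
$$
\langle1\rangle\perp R_\xi\perp\langle a_1,\dots,a_s\rangle,
$$
where the $a_i$ are distinct squarefree monomials. Each $a_i$ involves at most two ordinary
variables, does not involve $\zeta$, and involves some variable other than $\xi_1,\dots,\xi_4$.
\end{proposition}
\begin{proof}
We list the parameters in order. All congruences are taken modulo the earlier parameters. Except in
Step~2, each block is a single parameter $u$, and we give a biquadratic polynomial congruent to
$au^2$. We call the restriction of $a$ to $Z$ the coefficient.

\smallskip\noindent\emph{Step 1: the parameters $y_i-x_i$, for $i=1,\dots,k$.}
For $j,l<i$ we have
$$
(x_jy_i-x_iy_j)(x_ly_i-x_iy_l)\equiv x_jx_l(y_i-x_i)^2.
$$
Take $(j,l)=(0,0)$ for $i=1$, $(j,l)=(0,1)$ for $i=2$, and $(j,l)=(1,i-1)$ for $i\ge3$. The first
coefficient is $1$, which gives the summand $\langle1\rangle$. The others are
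$\theta,\theta\lambda_2,\dots,\theta\lambda_{k-1}$. From now on, every polynomial of degree at most
$4$ in the $x_i$ is congruent to a biquadratic polynomial.

\smallskip\noindent\emph{Step 2: the monomials $t_1\xi_j$.}
Let $z_j$ be the $x$-coordinate belonging to $t_1\xi_j$. The five parameters $u_j=z_j-t_1\xi_j$ form
one block. Since $(t_1,z_1,\dots,z_5)=t_1\xi+(0,u_1,\dots,u_5)$, the quartic
$R(\xi\wedge(t_1,z_1,\dots,z_5))$ equals $R_\xi(u_1,\dots,u_5)$.

\smallskip\noindent\emph{Step 3: the monomials $t_{[i,j]}$.}
We order these by increasing $j$, and for fixed $j$ by decreasing $i$. Let $z$ be the $x$-coordinate
belonging to $\lambda=t_{[i,j]}$, and let $u=z-\lambda$. Call a monomial of \eqref{eq:list} available
if it has degree at most $1$ or was treated earlier. If $g$ is available and $g\lambda$ is a product
of two available monomials, then $gu$ is congruent to a quadratic polynomial in $x$. Two such
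monomials $g,g'$ therefore give the coefficient $gg'$. We choose them as follows.
$$
\begin{array}{c|cc|cc}
 & g & g\lambda & g' & g'\lambda\\ \hline
i\ge2 & t_{i-1} & t_{[i-1,j-1]}\cdot t_j & t_{[i+1,j-1]} & t_{[i,j-1]}\cdot t_{[i+1,j]}\\
i=1,\ j\ge4 & 1 & t_{[1,j-1]}\cdot t_j & t_{[2,j-1]} & t_{[1,j-1]}\cdot t_{[2,j]}\\
i=1,\ j=3 & \xi_1 & (t_1\xi_1)\cdot t_{[2,3]} & \xi_5 & (t_1\xi_5)\cdot t_{[2,3]}\\
i=1,\ j=2 & 1 & t_1\cdot t_2 & \xi_5 & (t_1\xi_5)\cdot t_2
\end{array}
$$

\smallskip\noindent\emph{Step 4: the parameters $u=y_{i,d}-\mu_{i,d}$, in lexicographic order.}
The monomials $\mu_{i,d-1}$ and $\mu_{i-1,d}$ are congruent to $y$-coordinates. By \eqref{eq:grid},
both $t_{[2d-1,2d]}u$ and $t_iu$ are congruent to polynomials of bidegree at most $(1,1)$. Their
product gives the coefficient $t_{2d-1}t_{2d}t_i$.

\smallskip\noindent\emph{Step 5: the parameters $f_0,\dots,f_b$.}
Both $f_0$ and $t_Nf_0=t_N\zeta+t_{[1,N]}\ell_0$ are congruent to quadratic polynomials in $x$. This
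gives the coefficient $t_N$. For $\alpha\ge1$, write $I_\alpha=\{i+1,\dots,i+d-1\}$, so that
$3e\le i\le h'$ and $d\le e$. With $\phi=t_{[2d+1,2e]}$, the polynomials
$$
t_i\phi f_\alpha=t_i\phi+\ell_\alpha\mu_{i-1,d},\qquad
t_{i+d}\phi f_\alpha=t_{i+d}\phi+\ell_\alpha\mu_{i,d}
$$
are congruent to polynomials of bidegree at most $(1,1)$. Up to the square $\phi^2$, the coefficient
is $t_it_{i+d}$. For $\alpha=b$ this equals $t_{h'}$.

\smallskip
Together these functions form a regular system of parameters along $Z$. We check that the
coefficients are distinct. Those of Step~1, apart from the first, are the only ones involving
$\theta$. Among the rest, only those from the last two rows of the table involve $\xi_5$. The
remaining coefficients have the following sets of indices:
\begin{enumerate}
\item $\{i-1\}\cup\{i+1,\dots,j-1\}$, where $2\le i<j\le N$;
\item $\{2,\dots,j-1\}$, where $4\le j\le N$;
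\item $\{2d-1,2d,i\}$, where $1\le d\le e$ and $2e<i\le h'$;
\item the sets from Step~5, which have one or two elements, the largest being at least $N$.
\end{enumerate}
The sets of each type are distinct from one another; for type (4) we use $h'>N$. A set of type (2)
or (3) contains the successor of its least element, and a set of type (1) does not. The least element
is even in type (2) and odd in type (3). Finally, sets of types (1) and (2) lie in $\{1,\dots,N-1\}$
and sets of type (3) have three elements, so none of them has type (4). The last sentence of the
proposition can be read off from the list.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
We keep the notation of Section~\ref{sec:construction}. In each interval $I_\alpha$ choose two
distinct indices $p_\alpha$ and $q_\alpha$. We take $(p_0,q_0)=(2,1)$, and indices of ordinary
variables for $\alpha\ge1$. Let $M\simeq(\ZZ/2)^h$ be the group of monomials modulo squares, and let
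$\overline M$ be its quotient by the classes
$$
\rho_\alpha=c_\alpha\nu_\alpha/t_{p_\alpha}\qquad(0\le\alpha\le b).
$$
The variables other than the $t_{q_\alpha}$ form a basis of $\overline M$. Let
$\Xi\subset\overline M$ be the span of $\xi_1,\dots,\xi_4$.

\begin{lemma}\label{lem:anisotropic}
Let $g_1,\dots,g_l$ be monomials whose classes in $\overline M$ are distinct and lie outside $\Xi$.
Then $\langle1\rangle\perp R_\xi\perp\langle g_1,\dots,g_l\rangle$ is anisotropic over $\CC(Z)$.
\end{lemma}
\begin{proof}
Consider the rational function field over $K_0$ in the variables other than $\xi_1,\dots,\xi_4$ and
the $t_{q_\alpha}$. Give these variables real weights which are linearly independent over $\QQ$. We
take all weights positive, except that those of the $t_{p_\alpha}$ are negative and very large in
absolute value. Let $\Lambda$ be the completion for this monomial valuation. Its residue field is
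$K_0$, and its value group $\Gamma$ satisfies $\Gamma/2\Gamma=\overline M/\Xi$.

Fix $\alpha$, and write $t=t_{q_\alpha}$, $\nu_\alpha=\nu't$ and $\ell_\alpha=\ell'+t$. The
substitution $t=-c_\alpha z/(\nu'\ell')$ turns $f_\alpha=0$ into
$$
1-z+\varepsilon z^2=0,\qquad \varepsilon=\frac{c_\alpha}{\nu'\ell'^2}.
$$
By the choice of weights, $\varepsilon$ has positive valuation and $\ell'/t_{p_\alpha}$ is a unit
with residue $1$. Hensel's lemma gives a root $z$ with residue $1$. It also shows that $z$ and
$\ell'/t_{p_\alpha}$ are squares, so $\rho_\alpha$ becomes a square in $\Lambda$.

Doing this for each $\alpha$, we obtain a $\Lambda$-point of $Z$ with $h-b-1$ algebraically
independent coordinates, and hence an embedding $\CC(Z)\subset\Lambda$. Over $\Lambda$ we may replace
each $g_i$ by the squarefree monomial in the basis variables which has the same class in
$\overline M$.

Now apply Lemma~\ref{lem:springer}. Since $\xi_5$ has positive valuation, the form
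$\langle1\rangle\perp R_\xi$ reduces to the anisotropic form $\psi$ of Proposition~\ref{prop:seed}.
Group the $g_i$ by their classes in $\Gamma/2\Gamma$, none of which is zero. Each group is a multiple
of a diagonal form in distinct squarefree monomials in $\xi_1,\dots,\xi_4$, and such a form is
anisotropic over $K_0$.
\end{proof}

Let $\mathcal P$ be the set of products $\lambda_i\lambda_j$ with $i<j$ in which at least one factor
is an ordinary variable. The list \eqref{eq:list} consists of the ordinary variables and
$c=\binom{N+1}{2}+13$ monomials which involve none of them. Hence
\begin{equation}\label{eq:count}
|\mathcal P|=\binom{k+1}{2}-\binom c2 .
\end{equation}

\begin{lemma}\label{lem:classes}
The monomials $a_1,\dots,a_s$ of Proposition~\ref{prop:presentation} have distinct classes in
$\overline M$, all outside $\Xi$. The same is true of the elements of $\mathcal P$.
\end{lemma}
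\begin{proof}
The monomial $\rho_0=\zeta t_1t_{[3,3e]}$ involves no ordinary variable. For $\alpha\ge1$, the
monomials $\rho_\alpha$ involve disjoint sets of at least five ordinary variables each. So a class in
$M$ which involves at most four ordinary variables and is trivial in $\overline M$ equals $1$ or
$\rho_0$. As the $a_i$ do not involve $\zeta$, the first statement follows from
Proposition~\ref{prop:presentation}.

An element of $\mathcal P$ involves one or two ordinary variables, so its class is not in $\Xi$. If
two different elements of $\mathcal P$ had the same class, their product would be $\rho_0$ in $M$.
They would then have the form $t\lambda_i$ and $t\lambda_j$, with $t$ ordinary and
$\lambda_i\lambda_j=\rho_0$ in $M$. One of $\lambda_i,\lambda_j$ would be $\zeta$ and the other
$t_1t_{[3,3e]}$. But the latter is not in the list \eqref{eq:list}.
\end{proof}

\begin{proposition}\label{prop:range}
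There is a constant $C_0$ with the following property. Suppose that $k$ is sufficiently large and
$$
m\ge k,\qquad n\ge2k^{6/5},\qquad m+n\le k+\binom{k+1}{2}-C_0k^{4/5}.
$$
Then a very general hypersurface of bidegree $(2,2)$ in $\PP^m\times\PP^n$ is not retract rational.
\end{proposition}
\begin{proof}
Since $c=O(k^{2/5})$ and $b=O(k^{4/5})$, we can choose $C_0$ with
$\binom{c+1}{2}+b\le C_0k^{4/5}$. The number $s$ is at most the codimension of $Z$ in
$\AA^k\times\AA^{n_0}$, so
$$
s\le k+n_0-(h-b-1)\le n_0+c+b.
$$
Together with \eqref{eq:count}, this gives
$$
|\mathcal P|-s\ \ge\ \binom{k+1}{2}-C_0k^{4/5}-n_0\ \ge\ (m-k)+(n-n_0).
$$

Regard $\AA^k\times\AA^{n_0}$ as a coordinate subspace of $\AA^m\times\AA^n$. By
Lemma~\ref{lem:classes}, we can assign to each additional coordinate $z$ its own element
$g_z\in\mathcal P$, whose class in $\overline M$ differs from those of $a_1,\dots,a_s$. Append these
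coordinates to the parameters of Proposition~\ref{prop:presentation}, each as a separate block. If
$g_z=\lambda_i\lambda_j$, use the biquadratic polynomial $x_ix_jz^2$ when $z$ is a $y$-coordinate,
and $y_iy_jz^2$ when $z$ is an $x$-coordinate. Both are congruent to $g_zz^2$.

We obtain a presentation of $Z\subset\AA^m\times\AA^n$. Its form represents $1$, and it is
anisotropic by Lemmas~\ref{lem:anisotropic} and~\ref{lem:classes}. As $Z$ is not uniruled,
Proposition~\ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $C\ge C_0$. Enlarging $C$ makes the range of the theorem empty for any given finite set of values
of $m$, so we may assume that $m$ is large. If $n\ge2m^{6/5}$, apply Proposition~\ref{prop:range} with
$k=m$. If $m\le n<2m^{6/5}$, apply it with $k=\lfloor m^{2/3}\rfloor$. This is possible because
$2k^{6/5}\le2m^{4/5}\le n$ and $m+n\le3m^{6/5}$, while $\binom{k+1}{2}$ is asymptotic to $m^{4/3}/2$.
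\end{proof}

\begin{remark}
For $n>m$, these families also have smooth rational members. Take a general hypersurface containing
$\PP^m\times\{y\}$ for a point $y$. Its derivative along this subvariety is given by $n$ general
quadrics on $\PP^m$, which have no common zero, and it is smooth elsewhere by Bertini's theorem. It is
rational because the projection to $\PP^m$ has a section. So for $n>m$ in the range of
Theorem~\ref{thm:main}, rationality varies in the smooth family, as it does in \cite{HPT} for
$(m,n)=(2,3)$.
\end{remark}

\end{document}
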